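# Downsampling the Dimension: Constant-Query Testing under All Product Distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study property testing when distance is measured under an unknown product distribution. Harms and Yoshida showed how to make the cost of such problems independent of the support size. We show that, for a large family of properties, it can also be made independent of the dimension.

Let $\mathcal C$ be any class of Boolean-valued functions that is closed under minors and has sublinear total influence. We prove that, under every product distribution, the distance from a function to $\mathcal C$ is approximated by the distance of a random minor of constant size. We obtain:

1. A one-sided tester and a distance approximator for every such class, using a constant number of samples and non-adaptive queries.
2. In particular, such algorithms for intersections of halfspaces, functions of polynomial threshold functions, and small neural networks on $\{0,1\}^d$, with no restriction on the biases.
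3. A structure theorem that describes low-degree functions on arbitrary product spaces by Poisson processes, quasirandom hypergraphs, and Gaussian fields.

The proof uses compactness and gives no explicit bound on the constant.

## 1 Introduction

Halfspaces can be tested with $\mathrm{poly}(1/\epsilon)$ queries under the uniform distribution on $\{0,1\}^d$ and under the Gaussian [MORS10]. Under an arbitrary unknown distribution they require $\widetilde\Omega(d)$ queries [CP22]. Decision lists show a similar gap [DLM+07, CFP24]. It is natural to ask how much a constant-query tester must know about the distribution. See [CFHS26] for another recent approach to this question.

Product distributions are the first case to consider. Harms and Yoshida [HY22] introduced *downsampling*, which replaces an unknown product distribution by the uniform distribution on a grid $[r]^d$. They used it to test monotonicity and convexity, and to learn functions of halfspaces and polynomial threshold functions (PTFs). Their method shrinks each coordinate but keeps all $d$ coordinates, as a learning algorithm must.

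We show that a tester can shrink the number of coordinates too. One algorithm works for all the classes that we consider, and it needs no assumption on the marginals.

**Organization.** Section 1.1 states the results and Section 1.2 describes the proof. Section 2 reduces the problem to low-degree functions on hypergrids. Sections 3–5 develop the structure theory of these functions. Section 6 proves the main theorem. Testing terminology is in the Glossary.

### 1.1 Results

All functions are measurable. A *minor* of $f:A_1\times\dots\times A_d\to\{\pm1\}$ is a function on a product $B_1\times\dots\times B_k$ of the form
$$y\mapsto f\big(\phi_1(y_{\pi(1)}),\dots,\phi_d(y_{\pi(d)})\big),\qquad \pi:[d]\to[k],\quad \phi_i:B_{\pi(i)}\to A_i .$$
Between hypercubes, this means substituting a literal or a constant for each variable. A nonempty class $\mathcal C$ is *minor-closed* if it contains all minors of its members. Let $I_{\mathcal C}(k)$ be the largest total influence of a member of $\mathcal C$ on the uniform hypercube $\{0,1\}^k$. Call $\mathcal C$ *stable* if $I_{\mathcal C}(k)=o(k)$.

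Given a product distribution $\mu$, draw $X^1,\dots,X^m\sim\mu$ and a uniformly random $\pi:[d]\to[m]$. For $y\in[m]^m$ define
$$\Psi(y)_i=X_i^{\,y_{\pi(i)}} .$$
Thus the coordinates are split into $m$ random blocks, and each block is copied from one of the samples. We call $f\circ\Psi$ the *random minor* of $f$ and give its domain the uniform distribution.

**Theorem 1.1.** *Let $\mathcal C$ be minor-closed and stable, and let $\epsilon>0$. There is $m_0=m_0(\mathcal C,\epsilon)$ such that for all $m\ge m_0$, all $d$, all product distributions $\mu$, and all $\{\pm1\}$-valued $f$,*
$$\mathbb E\,\big|\mathrm{dist}(f\circ\Psi,\mathcal C)-\mathrm{dist}_\mu(f,\mathcal C)\big|\le\epsilon .$$

An algorithm can query the whole minor. It can then output the distance of the minor to $\mathcal C$, or accept exactly when that distance is zero. Markov's inequality gives the following.

**Corollary 1.2.** *Every minor-closed stable class has a distance approximator and a one-sided tester that are distribution-free under (finite or continuous) product distributions. Both are non-adaptive. Their sample and query complexities depend only on the class and on $\epsilon$.*

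| Class | Uniform hypercube | Gaussian | All products on $\{0,1\}^d$ |
|---|---|---|---|
| Halfspaces | [MORS10] | [MORS10] | Cor. 1.2 |
| Intersections of $s$ halfspaces | Cor. 1.2 | [DMN21] | Cor. 1.2 |
| Decision lists | [DLM+07] | – | Cor. 1.2 |
| Every minor-closed stable class | Cor. 1.2 | – | Cor. 1.2 |

*Table 1: Testers whose complexity is independent of $d$.*

A class of functions on hypercubes that is closed under substituting literals and constants extends to a minor-closed class: add all minors of its members. This adds no functions on hypercubes, so the theorem applies to the original class whenever it is stable.

#### 1.1.1 Functions of Halfspaces and PTFs

De, Mossel, and Neeman [DMN21] gave tolerant testers for intersections of halfspaces under the Gaussian. We know of no earlier dimension-free tester under all product distributions on $\{0,1\}^d$, even for one halfspace.

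Fix $s$, $r$, and a nonempty set $\mathcal B$ of functions $\{\pm1\}^s\to\{\pm1\}$. Consider the functions $g(h_1,\dots,h_s)$ on hypercubes, where $g\in\mathcal B$ and each $h_i$ is a PTF of degree at most $r$. This class is closed under substitution. It is stable because each $h_i$ on $k$ variables has total influence $o(k)$ [DHK+10], in fact at most $8r\sqrt k$ [Ope26]. So Corollary 1.2 applies.

It also applies to thresholded ReLU networks with $s$ units and arbitrary weights. These are closed under substitution, and each is a function of at most $(s+1)2^s$ halfspaces.

#### 1.1.2 DNFs and Decision Lists

Testing by implicit learning [DLM+07] applies to classes whose members are close to juntas. This condition fails for small biases, already for the OR of $d$ bits of bias $1/d$. Width-$r$ DNFs and $r$-decision lists are closed under substitution and are PTFs of degree $r$. Corollary 1.2 therefore covers them for all biases, with no bound on their length.

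#### 1.1.3 Large Alphabets

The functions $\mathrm{sign}\big(\sum_{|S|\le r}\phi_S(x_S)\big)$, with arbitrary $\phi_S$, form a minor-closed stable class. So do functions of $s$ of these. Hence they are testable under every product distribution on $\mathbb R^d$.

For bounded $d$, Theorem 1.1 concerns dense partite hypergraphs. It is a counterpart in unbounded dimension of the theorems on testing and estimating hereditary properties of graphs and hypergraphs [AS08, FN07, RS09, AT10].

#### 1.1.4 Limitations

Stability alone is not enough. Monotone halfspaces are stable and are closed under substituting variables and constants, but they are not testable with constantly many queries [CST14]. We do not know whether stability can be dropped. Ordinary halfspaces on $\mathbb R^d$ are not minor-closed, so on $\mathbb R^d$ the theorem covers their additive version from Section 1.1.3.

### 1.2 Techniques

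A function close to $\mathcal C$ has a random minor close to $\mathcal C$. The difficulty is the converse: we must construct a member of $\mathcal C$ on $d$ variables from members on $m$ variables.

Suppose there are counterexamples $f_1,f_2,\dots$ with growing $m$. We show that, for $l\gg j$, the low-degree part of $f_j$ is approximately a minor of the low-degree part of $f_l$, by a map that factors through the random minor of $f_l$. The map also nearly preserves the distribution. A member of $\mathcal C$ that fits the random minor then pulls back to one that fits $f_j$. The idea of using an event of tiny but positive probability in a limit object comes from Lovász and Szegedy [LS10].

To construct the map we must describe all low-degree functions. They can depend on four kinds of data:

- the values of influential coordinates;
- which of many rare patterns occur;
- arbitrary relations among those values and patterns;
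- sums that behave like Gaussians.

These can be nested. For example, a rare pattern can determine which coordinate is influential. We prove that the four kinds suffice (Theorem 5.1) and find their joint limit at any finite set of correlated points (Theorem 4.4).

Several ingredients have predecessors. Separating rare patterns from the rest is related to pseudo-juntas [Hat12] and global hypercontractivity [KLLM24]. The decomposition into nearly Gaussian polynomials follows the idea of [DS14, Kan17]. The hypergraph step is that of Elek and Szegedy [ES12].

## 2 Random Minors

We use the Efron–Stein decomposition $p=\sum_T p_T$ and the noise operator $T_\rho$ (see [OD14]). A *polynomial of degree at most $r$* is a function with $p_T=0$ for $|T|>r$. It is *homogeneous* if only sets of size $r$ appear. Unmarked norms are $L^2$ norms.

For real-valued $F$, let $\mathrm{cor}(F)=\sup_{g\in\mathcal C}\mathbb E[Fg]$, where $g$ has the same domain as $F$. This is 1-Lipschitz in $L^1$, and $\mathrm{cor}(f)=1-2\,\mathrm{dist}(f,\mathcal C)$.

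**Lemma 2.1.**

1. *For every $h$, $\mathrm{Var}_\Psi\big(\mathbb E_y h(\Psi y)\big)\le\|h\|^2/m$.*
2. *For every $\eta>0$ there is $D$ such that, for all large $m$ and all $\mu$ and $f$, both $\sup_{g\in\mathcal C}|\langle f^{>D},g\rangle|$ and $\mathbb E\sup_{g\in\mathcal C}|\langle f^{>D}\circ\Psi,g\rangle|$ are at most $\eta$.*

*Proof.* If $y,y'$ agree in a fraction $\theta$ of their coordinates, then $\Psi y,\Psi y'$ are $\theta$-correlated. Hence $\mathbb E_\Psi[h(\Psi y)h(\Psi y')]=\sum_r\theta^r\|h^{=r}\|^2$. For independent $y,y'$ we have $\mathbb E\theta=1/m$, which proves (1).

For (2) we use Peres's argument (see [OD14]). Let $g\in\mathcal C$, on any product space. Two samples and a random partition into $k$ blocks define a minor of $g$ on $\{0,1\}^k$. Flipping a random bit of a random input to this minor resamples each original coordinate with probability $1/k$. So for $\rho=1-1/k$,
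$$\|g-T_\rho g\|^2\le\langle g,g-T_\rho g\rangle\le 2I_{\mathcal C}(k)/k .$$
Fix $k$ so that $|\langle h,g\rangle|\le\|T_\rho h\|+\eta\|h\|/2$ for all $h$ and all $g\in\mathcal C$. Now $\|T_\rho f^{>D}\|\le\rho^D$ and $\mathbb E\|T_\rho(f^{>D}\circ\Psi)\|^2\le\mathbb E\theta^D$, where $\theta$ is the agreement fraction of a $\rho^2$-correlated pair in $[m]^m$. Since $\theta\to\rho^2$ in probability, a large $D$ suffices. ∎

**Conventions.** From now on, objects depend on an index $l\in\mathbb N$, which we usually omit. Limits are taken along a fixed nonprincipal ultrafilter, and "most $l$" means a set in that ultrafilter. "Bounded" means uniformly in $l$, and "whp" means with probability $1-o(1)$. Limit theorems for sequences apply by passing to subsequences.

**Lemma 2.2.** *Theorem 1.1 follows if, for all sequences $f_l:[n_l]^{d_l}\to\{\pm1\}$ with the uniform distribution and $n_l,m_l\to\infty$,*
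$$\lim\mathbb E\,\mathrm{cor}(f_l\circ\Psi)\le\lim\mathrm{cor}(f_l).\tag{1}$$
*Adding dummy coordinates changes neither side.*

*Proof.* Apply Lemma 2.1(1) to $\mathbf 1[f\ne g]$ for a nearly optimal $g$. The positive part of $\mathrm{dist}(f\circ\Psi,\mathcal C)-\mathrm{dist}_\mu(f,\mathcal C)$ then has expectation at most $m^{-1/2}$. So if the theorem fails, some sequence of functions and product distributions violates (1).

Both sides are 1-Lipschitz in $f$, so we may assume that $f$ is constant on the cells of a finite grid. Passing to the set of cells preserves the left side and cannot increase the right side. On a finite domain both sides are continuous in $\mu$. So we may assume that all marginal probabilities are positive multiples of $1/n$, with $n$ as large as we wish.

Now split each value into values of probability $1/n$. The law of the random minor is unchanged. So is $\mathrm{cor}(f)$, since a member of $\mathcal C$ on the larger domain can be restricted to a random representative of each old value. The same argument handles dummy coordinates. ∎

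Write $\|h\|_0=\mathbb E\min(1,|h|)$. A function is *approximable* by a class of functions if, for every $\epsilon>0$, some member of the class is within $\epsilon$ of it in $\lim\|\cdot\|_0$.

**Fact 2.3 (Gap).** *Given measures of bounded mass, a function $t\ge0$, and $\eta>0$, there are an arbitrarily small constant $\tau>0$ and $\tau'=o(1)$ such that $\{\tau'<t<\tau\}$ has limiting mass at most $\eta$.*

Indeed, the limiting mass of $\{t\ge\tau\}$ is bounded and monotone in $\tau$. Choose $\tau$ where it is near its supremum, and let $\tau'\to0$ slowly.

## 3 Tame Polynomials

We work on $[n]^d$ with $n\to\infty$. An *entry* is a pair $(i,v)\in[d]\times[n]$. A *pattern* is a set of entries with distinct coordinates, and its *domain* is the set of those coordinates. A pattern $e$ *occurs* in $x$ if $x$ extends it. Let $1_e$ be the indicator of this event, and put
$$\nu(e)=n^{-|e|},\qquad \bar1_e=\prod_{(i,v)\in e}\big(\mathbf 1[x_i=v]-1/n\big).$$
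A set $E$ of patterns of bounded size is *tight* if $\nu(E)=\sum_{e\in E}\nu(e)$ is bounded.

A homogeneous polynomial of degree $r$ can be written $p=\sum_{|b|=r}Q(b)\bar1_b$, where $Q(b)=p_{\mathrm{dom}\,b}(b)$ is its *kernel*. Let $\partial_ep=\sum_{T\supseteq\mathrm{dom}\,e}p_T(e,\cdot)$. Then
$$\|\partial_ep\|^2=\sum_{b\supseteq e}\nu(b\setminus e)Q(b)^2,\qquad \sum_e\nu(e)\|\partial_ep\|^2=2^r\|p\|^2.\tag{2}$$

**Definition 3.1.** A family of polynomials of bounded degree and norm is *tame* if $\|\partial_ep\|=o(1)$ uniformly over its members $p$ and over nonempty patterns $e$.

For a homogeneous polynomial of degree $r\ge1$ and $0<s<r$, view $Q(a\cup b)$ as an operator between the $L^2(\nu)$ spaces on patterns of sizes $s$ and $r-s$. Its value is zero when the domains meet. A tame homogeneous family is *flat* if all these operators have norm $o(1)$, uniformly.

### 3.1 Removing Rare Patterns

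**Lemma 3.2.** *Every polynomial of bounded degree and norm is approximable by functions $\sum_{e\in E}1_e\,p_e$, where $E$ is tight and $(p_e)$ is tame.*

*Proof.* An *$(r,s)$-sum* is a function $P=\sum_{|e|=s}1_ep_e$ in which $p_e$ is homogeneous of degree $r$, does not depend on $\mathrm{dom}\,e$, and $\sum_e\nu(e)\|p_e\|=O(1)$. Our polynomial is a sum of $(r,0)$-sums. We approximate all $(r,s)$-sums by lexicographic induction on $(r,s)$.

Expanding $\bar1_e$ shows that $\bar P=\sum_e\bar1_ep_e$ differs from $P$ by $(r,s')$-sums with $s'<s$. Also
$$\|\bar P\|^2\le2^{r+s}\sum_e\nu(e)\|p_e\|^2,$$
because each Efron–Stein component receives contributions from at most $2^{r+s}$ domains. So the terms with $\|p_e\|<\delta$ add up to sums covered by induction, plus an error of norm $O(\sqrt\delta)$. The terms with $\|p_e\|>1/\delta$ all vanish with probability $1-O(\delta)$. We may therefore assume that the patterns form a tight set and that $\|p_e\|=O(1)$. If $r=0$ we are done.

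Otherwise let $Q_e$ be the kernel of $p_e$, and let $t(e,b)=\max_{\emptyset\ne c\subseteq b}\|\partial_cp_e\|$. Apply Fact 2.3 with the measure $\nu(e)\nu(b)Q_e(b)^2$, and split $\sum_bQ_e(b)\bar1_b$ into three parts.

- The terms with $\tau'<t<\tau$ contribute $O(\sqrt\eta)$ to $\|P\|_1$, by Cauchy–Schwarz.
- The terms with $t\le\tau'$ form a tame family. Indeed, fixing any nonempty $c$ in the truncated coefficients leaves an array of $L^2(\nu)$ norm at most $\tau'$. Passing to the kernel centers the coefficients in each value, which costs a factor of at most $2^r$.
- Assign each remaining $b$ to a nonempty $c\subseteq b$ with $\|\partial_cp_e\|\ge\tau$. By (2), these $c$ have bounded total measure. So this part is $\sum_c\bar1_cp_{e,c}$, where $p_{e,c}$ has degree $r-|c|$ and $\sum_c\nu(c)\|p_{e,c}\|=O(1)$. After expanding $\bar1_c$, its contribution to $P$ consists of $(r',s')$-sums with $r'<r$. ∎

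### 3.2 Moments and a Central Limit Theorem

The next lemma is a Rosenthal inequality of the type in [GLZ00].

**Lemma 3.3.** *For homogeneous $p$ of degree $r$,*
$$\|p\|_4^4\le C_r\sum_e\nu(e)\|\partial_ep\|^4,$$
*where the sum includes $e=\emptyset$. This remains true if, for some coordinates $i$, the vector $(\bar1_{(i,v)})_v$ is replaced by an independent centered Gaussian vector with the same covariance.*

*Proof.* Allow values in a Hilbert space and induct on $r$. Group the terms by their last coordinate. This gives martingale differences $\xi_i=\sum_v\bar1_{(i,v)}p_{i,v}$, with $\sum_vp_{i,v}=0$. The Burkholder–Rosenthal inequality [Pin94] states that
$$\mathbb E\Big|\sum_i \xi_i\Big|^4\le C\,\mathbb E\Big(\sum_i\mathbb E_{i-1}|\xi_i|^2\Big)^2+C\sum_i\mathbb E|\xi_i|^4 .$$
For Gaussian coordinates the second term is absorbed by the first. Hence
$$\mathbb E|p|^4\le C'\,\mathbb E\Big(\sum_{i,v}\tfrac1n|p_{i,v}|^2\Big)^2+C'\sum_{i,v}\tfrac1n\,\mathbb E|p_{i,v}|^4 .$$
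Apply the induction hypothesis to the vector-valued polynomial $(p_{i,v}/\sqrt n)_{i,v}$ and to each $p_{i,v}$. Their derivatives at $e$ have norms at most $\|\partial_ep\|$ and $\|\partial_{e\cup\{(i,v)\}}p\|$ respectively. ∎

**Lemma 3.4.** *Fixing a bounded number of coordinates changes the members of a tame family by $o(1)$ in $L^4$, uniformly. Sums, products, and homogeneous parts of tame families are tame.*

*Proof.* The claims about sums and homogeneous parts are immediate. Lemma 3.3 and (2) give $\|p\|_4=O(1)$, and $\|\partial_cp\|_4=o(1)$ for $c\neq\emptyset$. If $e$ has domain $S$, then $p|_e=\sum_{c\subseteq e}\mathbb E_S\partial_cp$, where $\mathbb E_S$ averages over the coordinates in $S$. So every such restriction, and hence $p$ itself, is within $o(1)$ of $\mathbb E_Sp$ in $L^4$.

It follows that $\|(pq)|_e-pq\|=o(1)$ for tame $p,q$. For nonempty $e$, the derivative $\partial_e(pq)$ is a signed combination of such restrictions, whose coefficients sum to zero and have bounded total size. So $pq$ is tame. ∎

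Let $\mathcal X$ be a fixed finite set and let $\kappa$ be a distribution on its partitions. A *$\kappa$-configuration* $(Z^x)_{x\in\mathcal X}$ of points in $[n]^d$ is drawn as follows. Independently for each coordinate, draw a partition from $\kappa$ and give each class an independent uniform value. Let $\theta(x,x')$ be the probability that $x,x'$ are in the same class.

**Lemma 3.5.** *Let $q_1,\dots,q_k$ be flat, with fixed degrees and $\langle q_s,q_t\rangle\to\mathbf 1[s=t]$. Let $Z$ be a $\kappa_l$-configuration, where $\kappa_l\to\kappa$. Then the fields $(q_t(Z^x))_{x\in\mathcal X}$ converge jointly to independent centered Gaussian fields with covariances $\theta(x,x')^{\deg q_t}$.*

*Proof.* We use Lindeberg's method as in [MOO10]. For each $i$ in turn, replace $(\bar1_{(i,v)}(Z^x))_{v,x}$ by a Gaussian array with the same covariance. Let $\Delta_i$ be the part of some $q_t$ that involves coordinate $i$. For a smooth test function, the total error is bounded by a constant number of sums $O(\sum_i\mathbb E|\Delta_i|^3)$.

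We have $\sum_i\mathbb E\Delta_i^2=O(1)$. Tameness gives $\|\partial_e\Delta_i\|=o(1)$ for every $e$, including $e=\emptyset$. So Lemma 3.3 and (2) give $\sum_i\mathbb E\Delta_i^4=o(1)$, for any choice of hybrids. By Cauchy–Schwarz the error is $o(1)$.

Each variable is now a multiple Wiener integral. The nontrivial contractions of its kernel with itself tend to zero, by flatness and $\|MM^*\|_{\rm HS}\le\|M\|_{\rm op}\|M\|_{\rm HS}$. A vector of multiple Wiener integrals of fixed orders, with vanishing contractions and convergent covariances, converges to a Gaussian vector [NP05, PT05]. The limiting covariances are as stated. ∎

## 4 Schemes and Their Limits

A scheme records the four kinds of data from Section 1.2.

**Definition 4.1 (Scheme).** A *scheme* has the following data, independent of $l$:

- a finite poset of *slots*, each either *dense* or *sparse*;
- a rank $r_t\ge1$ for each sparse slot $t$, and positive integers $\lambda$ and $B$;
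- a finite list of positive degrees for each set $K$ of slots.

The *label set* $U_t$ is $[n]$ for dense $t$ and $[\lambda n^{r_t}]$ for sparse $t$. Write $U_K=\prod_{t\in K}U_t$. The remaining data depend on $l$:

- Each $u\in U_{\le t}$ has a pattern, called its *petal*. If $t$ is dense, the petal is $\{(i,u_t)\}$, where $i$ depends only on $u_{<t}$. If $t$ is sparse, the petal has size $r_t$ and is injective in $u_t$.
- Each $u\in U_K$ has a homogeneous polynomial of each degree listed for $K$. If $K\ne\emptyset$, it also has a *color* in $[B]$.

An *atom* of slot $t$ is an element $u\in U_{\le t}$. Its label is $u_t$, and its *ancestors* are the atoms $u_{\le s}$ for $s<t$. It *occurs* in a point if its petal and the petals of all its ancestors occur there.

A *diagram* is a finite set of nodes. Each node has a slot $t$ and one ancestor in each slot $s<t$, and the ancestor relation is transitive. A *site* of slot $t$ is a choice of one node in each slot $s<t$, closed under ancestors. Each node sits at the site formed by its ancestors. A *tuple* is a set of nodes with distinct slots, possibly empty.

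Giving each node a label turns the nodes into atoms. Each site then has a set of available petals, and each tuple has polynomials and, if nonempty, a color.

**Definition 4.2 (Regularity).** A scheme is *regular* if the following hold for every fixed diagram with independent uniform labels. Let $Y$ be the set of all entries in the petals of its nodes.

- **(R1)** Whp the petals of distinct nodes have disjoint domains, unless they are dense nodes at the same site.
- **(R2)** For each sparse site $\sigma$, $\sum_bn^{-|b\setminus Y|}\to0$ in probability. The sum is over petals available at $\sigma$ that share a coordinate with $Y$, excluding the petals of nodes at $\sigma$.
- **(R3)** The colors of the nonempty tuples converge to independent uniform colors.
- **(R4)** The polynomials of the scheme are flat. The Gram matrix of all polynomials attached to the tuples tends to the identity in probability.

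**Definition 4.3 (View).** The *view* of points $(Z^x)_{x\in\mathcal X}$ consists of:

- the diagram of atoms that occur in at least one of the points;
- for each such atom $a$, the set $O(a)\subseteq\mathcal X$ where it occurs;
- the colors of the tuples, and the field $(q(Z^x))_x$ of each of their polynomials $q$.

We forget the labels and take views up to isomorphism. They form a countable disjoint union of Euclidean spaces modulo finite groups, which is a Polish space. A view restricts in the obvious way to any subset of $\mathcal X$. For a site $\sigma$, put $O(\sigma)=\bigcap_{a\in\sigma}O(a)$, which is $\mathcal X$ for an empty site.

Define a random view $\mathbf V_\kappa$ as follows. Process the slots from the bottom up, treating each site with $O(\sigma)\neq\emptyset$ independently.

- At a dense site, draw a partition from $\kappa$ and restrict it to $O(\sigma)$. Create one node for each class, with that class as its occurrence set.
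- At a sparse site of rank $r$, for each nonempty $O\subseteq O(\sigma)$, create an independent Poisson number of nodes with occurrence set $O$. The mean is $\lambda$ times the probability that $O$ is a class of the common refinement of $r$ independent partitions from $\kappa$, restricted to $O(\sigma)$.

Finally, draw independent uniform colors and independent centered Gaussian fields. A field of degree $r$ has covariance $\theta^r$. When $|\mathcal X|=1$, call this view $\mathbf V_\bullet$.

**Theorem 4.4.** *For a regular scheme and $\kappa_l\to\kappa$, the view of a $\kappa_l$-configuration converges in law to $\mathbf V_\kappa$.*

*Proof.* Fix a diagram $S$, with occurrence sets, that has positive probability under $\mathbf V_\kappa$. That probability is
$$|\mathrm{Aut}\,S|^{-1}\,\omega\,\exp\Big(-\sum_\sigma\Lambda_\sigma\Big).\tag{3}$$
Here $\omega$ is the product of the Poisson means for the sparse nodes and the partition probabilities for the dense sites. The number $\Lambda_\sigma$ is the total Poisson mean at the sparse site $\sigma$.

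Let $G\ge0$ be a bounded continuous function on views with diagram $S$, extended by zero. We show that its limiting expectation is at least $\mathbb E\,G(\mathbf V_\kappa)$. This suffices because the probabilities (3) sum to 1.

*Counting labellings.* The expectation is $|\mathrm{Aut}\,S|^{-1}$ times a sum over the labellings that could realize $S$. Keep only those that satisfy (R1) and give distinct labels to nodes of the same slot. These form a $1-o(1)$ fraction.

For such a labelling, let $A$ be the event that every node has its prescribed occurrence set. By (R1), $A$ factors over sparse nodes and dense sites. An outcome in which two classes receive the same required value costs an extra factor $O(1/n)$. Hence $\Pr[A]$ times the number of labellings is $\omega+o(1)$, and $\Pr[A]=\Theta(n^{-|Y|})$.

Given $A$, there are no further atoms precisely when no further petal at a sparse site $\sigma$ occurs in a point of $O(\sigma)$. A petal $b$ occurs with conditional probability $O(n^{-|b\setminus Y|})$. So by (R2) we may ignore petals that share a coordinate with $Y$. Let $N_\sigma$ count the other petals at $\sigma$ that occur in a point of $O(\sigma)$.

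Conditioning on $A$ does not affect these counts. By Lemma 3.4 it changes the fields by $o(1)$. It remains to find the joint limit of the counts, colors, and fields for a random labelling and an independent, unconditioned configuration.

*The joint limit.* The colors and fields have the required limit by (R3), (R4), and Lemma 3.5. For the counts we use Chen's method [Che75]. All petals at $\sigma$ are equally likely to occur in $O(\sigma)$, and these probabilities sum to $\Lambda_\sigma+o(1)$.

Choose one of these petals uniformly, and redraw its coordinates conditional on its occurring. Apply (R1) and (R2) to $S$ with one more node at $\sigma$. Whp the redrawing increases $N_\sigma$ by one and changes no other count. It changes the fields by $o(1)$. So the limit law satisfies
$$\mathbb E[N_\sigma\,\varphi(N,\cdot)]=\Lambda_\sigma\,\mathbb E[\varphi(N+1_\sigma,\cdot)]$$
for every bounded continuous $\varphi$ of finite support in $N$, where the dot denotes the colors and fields. This recursion forces the counts to be independent Poisson variables with means $\Lambda_\sigma$, independent of the colors and fields. The event $N=0$ therefore contributes the exponential in (3). ∎

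**Lemma 4.5 (Gluing).** *Let $\mathcal X=\mathcal X_1\cup\mathcal X_2$ with $\mathcal X_1\cap\mathcal X_2=\{z\}$. Suppose that $\kappa$ draws independent partitions of $\mathcal X_1$ and $\mathcal X_2$ and merges the two classes of $z$. Then the restrictions of $\mathbf V_\kappa$ to $\mathcal X_1$ and $\mathcal X_2$ are conditionally independent given its restriction to $z$.*

*Proof.* First generate the view at $z$. Then extend it, slot by slot.

Consider a site with $z\in O(\sigma)$. If it is dense, its partitions on the two sides are independent. If it is sparse, each node occurring at $z$ extends its occurrence set independently on the two sides. Every class that avoids $z$ lies on one side, so the remaining sparse nodes come from an independent Poisson process on each side. A site with $z\notin O(\sigma)$ contributes to at most one side.

For a tuple of nodes occurring at $z$, we have $\theta(x_1,x_2)^r=\theta(x_1,z)^r\theta(z,x_2)^r$ whenever $x_i\in\mathcal X_i$. So the two halves of each of its fields are independent given the value at $z$. Every other tuple appears in at most one of the two restrictions. ∎

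## 5 The Structure Theorem

Write $V(x)$ for the view of the single point $x$.

**Theorem 5.1.** *Let $p$ have bounded degree and norm, and let $\eta>0$. After adding dummy coordinates, there are a regular scheme and a bounded continuous function $H$, independent of $l$, such that*
$$\lim\mathbb E_x|p(x)-H(V(x))|\le\eta .$$

It suffices to approximate $p$ in $\|\cdot\|_0$ with a continuous $H$. Since $\|p\|$ is bounded, truncating $H$ then gives the $L^1$ bound. By Lemma 3.2 we may replace $p$ with $\sum_{e\in E}1_ep_e$. We construct the petals, polynomials, and colors in turn.

### 5.1 Petals

An *outline* is a set of coordinates together with at most one entry for each of them. We regard it as a subset of $[d]\cup([d]\times[n])$. A coordinate with no entry is *bare*, and we identify patterns with outlines that have no bare coordinate. For any subset, let $\nu=n^{-(\text{number of entries})}$. Define
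$$\deg_E(c)=\sum_{e\in E,\ e\supseteq c}\nu(e\setminus c).$$
Tightness gives $\sum_c\nu(c)\deg_E(c)=O(1)$.

**Making a gap.** The probability that some outline of degree above $1/\tau$ occurs in $x$ is $O(\tau)$. Apply Fact 2.3 to $\deg_E(c)$, with weight $\nu(e)$ on each pair $c\subseteq e\in E$. At an arbitrarily small cost in probability, we can keep only those $e$ all of whose sub-outlines have degree in $[0,\tau']\cup[\tau,1/\tau]$.

Let $\mathcal L$ consist of $\emptyset$ and the sub-outlines of retained patterns that have degree at least $\tau$. It contains all retained patterns. For $c\neq\emptyset$,
$$\deg_{\mathcal L}(c)\le\tau^{-1}\sum_{h\supseteq c}\nu(h\setminus c)\deg_E(h)=O(\deg_E(c)).$$
The same calculation bounds $\nu(\mathcal L)$. Hence, uniformly,
$$\deg_{\mathcal L}(c)=O(1)\ \text{ for all }c,\qquad \deg_{\mathcal L}(c)=o(1)\ \text{ for }c\notin\mathcal L.\tag{4}$$
Summing first over $h$ and then over the possible intersections gives
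$$\sum_{h,h'\in\mathcal L:\ h\cap h'\notin\mathcal L}\nu(h\cup h')=o(1).\tag{5}$$

Assign the coordinates at random to $L$ groups, for a large constant $L$. Delete from $\mathcal L$ every outline that contains any of the following:

1. two members of $\mathcal L$ whose intersection is not in $\mathcal L$;
2. an outline $h\cup\{(i,v)\}\notin\mathcal L$, where $h\in\mathcal L$ and $i$ is bare in $h$;
3. two coordinates in the same group.

By (4) and (5), the first two rules delete measure $o(1)$. For a suitable assignment the third deletes measure $O(1/L)$. Deletion is closed upwards, so (4) and (5) remain true. Discard the deleted patterns from our sum.

**Irreducible outlines.** The *new part* of $h\in\mathcal L$ is the set of its elements that lie in no proper sub-outline belonging to $\mathcal L$. Call $h$ *irreducible* if its new part is nonempty. By rule 1, each $h\in\mathcal L$ is partitioned by the new parts of its irreducible sub-outlines. An irreducible $h$ is of one of three kinds.

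- It has a bare coordinate $i$. Then $h\setminus\{i\}$ has degree at least 1, so it belongs to $\mathcal L$, and the new part is $\{i\}$. Call $h$ a *pointer* over $h\setminus\{i\}$.
- Its new part contains an entry $(i,v)$ but not $i$. Then $i$ is the new part of a pointer $h_0\subset h$, and rule 2 gives $h=h_0\cup\{(i,v)\}$. Call $h$ *dense*, with petal $\{(i,v)\}$.
- Otherwise its new part is a pattern. Call $h$ *sparse*, with this pattern as its petal.

By (4) there are boundedly many pointers over any outline. Number them. The *shape* of $h$ records the groups of its coordinates, which of its sub-outlines belong to $\mathcal L$, and the numbers of the pointers among them. Sub-outlines are described by groups, which is possible by rule 3. There are finitely many shapes.

The slots are the shapes of dense and sparse outlines, ordered by inclusion of outlines. This poset is the same for most $l$. An outline of shape $t$ has exactly one sub-outline of each shape $s<t$.

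**Assigning labels.** We identify dense and sparse outlines with atoms, from the bottom up. Given $u_{<t}$, consider the outlines of shape $t$ whose proper dense and sparse sub-outlines are the atoms $u_{\le s}$.

If $t$ is sparse, there are at most $\lambda n^{r_t}$ such outlines for a large constant $\lambda$, by (4). Give them distinct labels. Give each unused label a petal on its own new dummy coordinates.

If $t$ is dense, these outlines share a pointer. Use its coordinate for all $n$ petals. If there are no such outlines, use a new dummy coordinate reserved for $(t,u_{<t})$.

**Checking (R1) and (R2).** An atom with a non-dummy petal has an *anchor* in $\mathcal L$: its outline if it is sparse, and its pointer if it is dense. The new part of the anchor contains the coordinates of the petal. The anchor determines $t$ and $u_{<t}$, and also $u_t$ in the sparse case.

Label a diagram at random, and let $\bar Y$ be $Y$ together with its coordinates. Expose the labels from the bottom up. By (4), the next petal contains a specified set $c$ of non-dummy entries with conditional probability $O(\nu(c))$. So $\Pr[c\subseteq\bar Y]=O(\nu(c))$ for every non-dummy set $c$ of bounded size.

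By (5), whp any two members of $\mathcal L$ inside $\bar Y$ have their intersection in $\mathcal L$. On this event,
$$\text{irreducible outlines inside $\bar Y$ whose new parts meet are equal.}\tag{6}$$
Also, whp distinct nodes in one slot have distinct labels. This settles both conditions for dummy petals, and (6) gives (R1) for the others.

For (R2), let $h$ be the outline of a petal $b$ at $\sigma$ that shares a coordinate with $Y$. If $h\subseteq\bar Y$, then by (6) it is the anchor of a node, so $b$ is the petal of a node at $\sigma$. Otherwise $h\cap\bar Y$ is a proper sub-outline that meets the new part of $h$, so it is not in $\mathcal L$. There are boundedly many subsets of $\bar Y$, so (4) bounds the sum in (R2) by $o(1)$.

The same argument, with a random point in place of $Y$, shows that whp distinct atoms occurring in that point have petals with disjoint domains.

**What remains.** Each retained $e\in E$ is the union of the petals of its dense and sparse sub-outlines. It thus corresponds to a down-set $K$ of slots and a labelling $u\in U_K$. Our function is
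$$\sum_{K}\ \sum_{u\in U_K\text{ occurring in }x}p_{K,u}(x),\tag{7}$$
where $p_{K,u}$ is the corresponding $p_e$, or zero if there is none. These families are tame.

A labelling with disjoint petals occurs with probability $O(1/|U_K|)$. By Lemma 3.4, conditioning on its occurrence changes tame polynomials by $o(1)$. So it suffices to approximate each family $p_{K,u}(x)$, for *independent uniform* $u$ and $x$, by a fixed polynomial in the polynomials of the sub-tuples of $u$, with coefficients determined by their colors. Substituting these approximations into (7) gives a continuous function of $V(x)$.

### 5.2 Polynomials

Consider the Hilbert ultraproduct of the spaces $L^2(U_K\times[n]^d)$. Let $\mathcal T_{K,r}$ be the closure in it of the tame families of degree at most $r$ indexed by $U_K$. A *scalar* is a bounded function of the labels. For $r\ge1$, let $\mathcal D_{K,r}\subseteq\mathcal T_{K,r}$ be the closed span of:

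- $\mathcal T_{K,r-1}$;
- products of tame families of degrees $s$ and $r-s$, for $0<s<r$;
- scalars on $U_K$ times tame families of degree at most $r$ indexed by a proper subset of $K$.

Call a tame homogeneous family of degree $r$ *fresh* if it is orthogonal to $\mathcal D_{K,r}$.

Fresh families are dense in $\mathcal T_{K,r}\ominus\mathcal D_{K,r}$. To see this, use diagonalization to represent an element by polynomials $q_u$ whose derivatives are uniformly $o(1)$. Multiplication by a scalar is self-adjoint and preserves both spaces. So we may multiply by $\mathbf 1[\|q_u\|\le M]$, discard the negligible lower-degree part, and let $M\to\infty$.

Induction on $(r,|K|)$ now shows that every tame family is approximable by a polynomial in finitely many scalars and fresh families, indexed by subsets of $K$. Fresh families have two further properties.

*They are flat after a negligible change.* Let $\beta_u$ be the norm of one of the operators of $q_u$ in Definition 3.1. Multiply its top singular vectors by $\beta_u$. Each resulting vector is a contraction of the kernel with a unit vector. So by Cauchy–Schwarz they are kernels of tame families $a_u,b_u$. We have $\langle q_u,a_ub_u\rangle=\beta_u^3$, so freshness gives $\mathbb E\beta_u^3\to0$. Set $q_u=0$ on a suitable $o(1)$ fraction of the labels.

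*They are asymptotically orthogonal on distinct tuples.* Of two distinct tuples, one has a node that the other lacks. Let $q$ belong to that tuple and $q'$ to the other. Fix all labels outside the first tuple so as to maximize $\mathbb E|\langle q,q'\rangle|$. Then $q'$ depends on a proper subset of the labels of $q$. Multiply it by the scalar $\mathrm{sign}\langle q,q'\rangle$. Freshness gives $\mathbb E|\langle q,q'\rangle|\to0$.

It remains to orthonormalize within each tuple. For each $K$, $r$, and $u$, diagonalize the Gram matrix of the fresh families in use. Normalize the eigendirections with eigenvalue at least a small constant $\delta$. Since the coefficients are bounded, both properties are preserved. Replace each remaining direction by
$$l^{-1/2}\sum_{a=1}^l\prod_{s=1}^r\chi(x_{a,s}),$$
on its own new dummy coordinates, where $\chi$ is bounded and has mean 0 and variance 1.

The resulting polynomials satisfy (R4). Each original fresh family is within $O(\sqrt\delta)$ of a combination of them with scalar coefficients.

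### 5.3 Colors

We must approximate finitely many scalars by functions of colors satisfying (R3). We follow [ES12]. Pass to the Loeb spaces of the sets $U_K$. Let $\mathcal A_K$ be the $\sigma$-algebra generated by the projections to proper subsets of $K$. Scalars with $K=\emptyset$ can be replaced by their limits. Process the nonempty sets $K$ in order of decreasing size.

Round the scalars needed on $U_K$ and combine them into one finite-valued function $\gamma$. There is a uniform $[0,1]$-valued variable $\zeta$ independent of $\mathcal A_K$ and $\gamma$ jointly. Indeed, take a random function on each finite set $U_K$ and apply Hoeffding's inequality. There are only $2^{o(|U_K|)}$ intersections of cylinders over proper subsets of $K$, since every $|U_t|\to\infty$.

Partition $[0,1]$ into intervals whose lengths are the conditional probabilities of the values of $\gamma$ given $\mathcal A_K$. Use $\zeta$ to choose a uniform point $\xi_K$ in the interval for the actual value of $\gamma$. Then $\xi_K$ is uniform and independent of $\mathcal A_K$, and $\gamma$ is determined by $\xi_K$ and the conditional probabilities. Approximate those probabilities using finitely many indicators on proper subsets of $K$. Add these indicators to the scalars still to be processed.

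At the end, each original scalar on $U_K$ is approximated by a function of $(\xi_{K'})_{K'\subseteq K}$. For large $B$, it is also approximated by a function of the colors $\lceil B\xi_{K'}\rceil$. Up to null sets, these colors come from colorings of the finite sets $U_{K'}$.

To check (R3), take a maximal tuple in any finite collection of tuples and fix the labels outside it. The other colors depend on proper subsets of its labels. Its own color is uniform on each intersection of such cylinders, up to an additive error that is uniformly $o(1)$. Remove this tuple and repeat. This proves (R3) and completes the proof of Theorem 5.1. ∎

## 6 Proof of the Main Theorem

We prove (1). Fix $\eta>0$. Choose $D$ by Lemma 2.1 and apply Theorem 5.1 to $f_l^{\le D}$. Write $\Omega_l$ for the enlarged domain, and put $F_l(x)=H(V_l(x))$. Replacing $f_l$ by $F_l$ changes each side of (1) by at most $2\eta$. So it suffices to prove that, for most $j$,
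$$\lim_l\mathbb E\,\mathrm{cor}(F_l\circ\Psi)\le\mathrm{cor}(F_j)+\eta.\tag{8}$$

### 6.1 A Finite Instance Appears in the Limit

Fix $j$ and take $\mathcal X=\Omega_j$. Let $\kappa$ partition $\Omega_j$ according to the value of a uniformly random coordinate. Let $W$ be the view, under the $j$-th scheme, of all the points of $\Omega_j$.

The diagram, occurrence sets, and colors of $W$ have positive probability under $\mathbf V_\kappa$. Indeed, a dense site splits its occurrence set according to one coordinate. A sparse petal of rank $r$ selects a class of the partition by $r$ coordinates. Every assignment of colors is possible.

The covariance $\theta^r$ is a positive combination of the projections onto functions of $x_S$, over all $S$ with $1\le|S|\le r$. So a Gaussian field of degree $r$ is nondegenerate on the space of polynomials of degree at most $r$ on $\Omega_j$. This space contains the corresponding field of $W$.

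For $0<\rho<1$, form $W^\rho$ by replacing each field $q$ of $W$ with $\rho q+\sqrt{1-\rho^2}\,G$, where $G$ is an independent Gaussian field of the same degree. A Gaussian of strictly smaller covariance has a bounded density with respect to the original one. Therefore **the law of $W^\rho$ has a bounded continuous density $w$ with respect to the law of $\mathbf V_\kappa$.** Extend $w$ to all views by projecting each field onto the polynomials of the appropriate degree.

Let $k_\rho(v',\cdot)$ be the density, with respect to $\mathbf V_\bullet$, of a one-point view $v'$ perturbed in the same way. Restricting to a point $x\in\Omega_j$ gives
$$\mathbb E\big[w(\mathbf V_\kappa)\ \big|\ \mathbf V_\kappa|_x=v\big]=k_\rho(V_j(x),v).\tag{9}$$
Define the bounded continuous function
$$H_j(v)=\mathbb E_{x\in\Omega_j}\big[H(V_j(x))\,k_\rho(V_j(x),v)\big].$$

The map $v'\mapsto H(v')k_\rho(v',\cdot)$ is bounded and continuous into $L^1(\mathbf V_\bullet)$. By Theorem 4.4, $V_j(x)\to\mathbf V_\bullet$ in law. So $H_j$ converges in $L^1(\mathbf V_\bullet)$ to the Ornstein–Uhlenbeck smoothing of $H$, which in turn tends to $H$ as $\rho\to1$. Fix $\rho$ so that, for most $j$,
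$$\|H_j-H\|_{L^1(\mathbf V_\bullet)}\le\eta.\tag{10}$$
Fix such a $j$. From now on only $l$ varies.

### 6.2 Pulling Back a Member of the Class

Let $m=m_l$. Define a random map $\Phi:\Omega_j\to[m]^m$, independent of $\Psi$. Each output coordinate independently chooses a uniform input coordinate and applies a uniformly random function $[n_j]\to[m]$ to it.

Let $R$ be the view, under the $l$-th scheme, of the points $(\Psi\Phi x)_{x\in\Omega_j}$. Given $\Phi$, these points form a $\kappa_l$-configuration, where $\kappa_l$ is the empirical distribution of the $m$ partitions defined by the output coordinates. Since $m\to\infty$, we have $\kappa_l\to\kappa$ in probability. Theorem 4.4 gives $\mathbb E\,w(R)\to1$.

Let $g_\Psi\in\mathcal C$ attain $\mathrm{cor}(F_l\circ\Psi)$. The function $g_\Psi\circ\Phi$ is a minor of $g_\Psi$, so it belongs to $\mathcal C$. Take a uniform $x\in\Omega_j$ and put $y=\Phi x$. Since $w\ge0$,
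$$\mathbb E\big[w(R)F_j(x)\,g_\Psi(y)\big]\le\mathrm{cor}(F_j)\,\mathbb E\,w(R)=\mathrm{cor}(F_j)+o(1).\tag{11}$$
The point $y$ is uniform and independent of $\Psi$. The next claim shows that the reweighting cannot exploit the dependence of $g_\Psi$ on $\Psi$.

**Claim 6.1.** $\ \mathbb E[w(R)F_j(x)\mid\Psi,y]-H_j(V_l(\Psi y))\to0$ *in $L^2$.*

*Proof.* Draw $(x,\Phi)$ and $(x',\Phi')$ conditionally independently given $y$, and use the same $\Psi$ for both. Let $R,R'$ be the two views, and put $v=V_l(\Psi y)$. The squared norm in the claim equals
$$\mathbb E\Big[\big(w(R)F_j(x)-H_j(v)\big)\big(w(R')F_j(x')-H_j(v)\big)\Big].\tag{12}$$

The points $x,x'$ are independent and uniform. Fix them, and identify the point $x$ of one copy of $\Omega_j$ with the point $x'$ of another. Each output coordinate chooses independent input coordinates in the two copies. Apart from the common value at $y$, the values it assigns are distinct with probability $1-O(1/m)$. The output coordinates are independent. So the empirical distribution of their partitions converges in probability to the glued distribution of Lemma 4.5.

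The integrand in (12) is a bounded continuous function of the joint view. By Theorem 4.4 we may compute its limit in the glued model. There $v$ has law $\mathbf V_\bullet$ for every $x,x'$, and the two views are independent given $v$. By (9), after averaging over $x$ and $x'$, each factor has conditional mean zero given $v$. So (12) tends to zero. ∎

By the claim, the left side of (11) is $\mathbb E[H_j(V_l(\Psi y))\,g_\Psi(y)]+o(1)$. The point $\Psi y$ is uniform in $\Omega_l$. So by Theorem 4.4 and (10), replacing $H_j$ with $H$ changes this expectation by at most $\eta+o(1)$. After that replacement it equals $\mathbb E\,\mathrm{cor}(F_l\circ\Psi)$. This proves (8). Letting $\eta\to0$ proves (1), and Theorem 1.1 follows. ∎

## A Glossary

The *distance* from $f$ to $\mathcal C$ is $\mathrm{dist}_\mu(f,\mathcal C)=\inf_{g\in\mathcal C}\Pr_{x\sim\mu}[f(x)\ne g(x)]$. The *total influence* of a function on $\{0,1\}^k$ is the expected number of single-bit flips that change its value at a uniform point.

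An algorithm is *distribution-free under product distributions* if it is correct for every product distribution $\mu$, given samples from $\mu$ and queries to $f$. It is *non-adaptive* if its queries do not depend on earlier answers.

A *one-sided tester* always accepts members of $\mathcal C$, and rejects functions at distance more than $\epsilon$ with probability at least $2/3$. A *distance approximator* outputs the distance to within $\pm\epsilon$ with probability at least $2/3$. It yields a *tolerant tester* for any two distinct distance thresholds.
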